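\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{{\rm U}}
\newcommand{\V}{{\rm V}}
\newcommand{\Fl}{\mathcal{F}\!\ell}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fL}{\mathfrak{L}}

\newtheorem{thm}{Theorem}[section]
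\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Overconvergent forms of arbitrary slope]{An Extension Lemma And Overconvergent Forms Of Arbitrary Slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an identity theorem and an extension lemma for automorphic
bundles relative to the Hodge--Tate period map. We use them to show, on
any Shimura variety and at any prime, that the slope hypothesis in the
classicality theorem of Coleman and Kassaei can be traded for linear
relations among unipotent translates. In particular, a finite slope
overconvergent elliptic or Siegel modular form is classical once its
Fourier coefficients agree with those of a classical form on a single
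residue class modulo a power of $p$, and every overconvergent eigenform
for the spherical Hecke algebra at $p$ is classical. Neither statement
restricts the size of the slope or the weight.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, an integer $N\geq 5$ not divisible by $p$, and integers
$m\geq 1$ and $k$. We work over $\Cp$, with $v(p)=1$. A modular form of
weight $k$ and level $\Gamma_1(Np^m)$ is {\it overconvergent} if it is
given on a strict neighbourhood of the ordinary component through
$\infty$, and {\it classical} if it continues to the whole modular curve.
The basic criterion for classicality is due to Coleman. In the following
form it was proved by Kassaei.

\begin{thm}[Coleman \cite{Co1,Co2}, Kassaei \cite{Kas1}]\label{CK}
Suppose that $f$ is overconvergent of weight $k$ and that $R(\U_p)f$ is
classical, where the roots of the polynomial $R$ have valuation less than
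$k-1$. Then $f$ is classical.
\end{thm}

There are non-classical eigenforms of slope $k-1$, so the bound cannot be
raised. Small slope theorems are now known on many Shimura varieties; see
\cite{BPS,TX}, and the work of Boxer and Pilloni \cite{BP} on data of
abelian type which are quasi-split at $p$. They give no information in
large slope or in singular weight. There one has criteria of two other
kinds. The first concerns Hecke eigensystems, and assumes that a Galois
representation is de Rham \cite{Ki,Pa,BCGP,Ji}. The second goes back to
Buzzard and Taylor \cite{BT}, who glue two overconvergent eigenforms whose
$n$-th coefficients agree for all $n$ prime to $p$. Their argument was
extended to higher level by Buzzard \cite{Bu}, and to Hilbert modular
forms in \cite{Kas2,KST,PS,Sa}. It depends on a detailed knowledge of the
non-ordinary locus, and as far as we know it has not been carried beyond
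forms of ${\rm GL}_2$.

The aim of this paper is a criterion which contains Theorem \ref{CK},
applies in every finite slope, and holds for an arbitrary Shimura datum
$(G,X)$ at an arbitrary prime. The definitions are in \S\ref{review}.
Briefly, a cocharacter of $G_{\Qp}$ determines a notion of overconvergent
form, an operator $\U$, a unipotent subgroup $\bN\subset G(\Qp)$, and
finitely many Schubert divisors $D$ in the flag variety. Each $D$ has a
stabilizer $\bN_D\subset\bN$, and gives an integer $c_D$ depending on the
weight. For a level $J$ at $p$ we put $\bN_J=\bN\cap J$.

\begin{thm}\label{mainintro}
Let $f$ be an overconvergent form such that $R(\U)f$ is classical, where
$R(0)\neq 0$. Assume that for each $D$ one of the following holds.
\begin{itemize}
\item[(S)] The roots of $R$ have valuation less than $c_D$.
\item[(T)] Up to a classical form, $f$ is a finite sum of translates
$u_jf_j$, where $f_j$ is overconvergent of finite slope and level $J_j$,
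and $u_j\in\bN-\bN_D\bN_{J_j}$.
\end{itemize}
Then $f$ is classical.
\end{thm}

A classical form satisfies (T) with the empty sum, so the criterion is
also necessary. On the modular curve there is one divisor, $\U=p\U_p$ and
$c_D=k$, so that case (S) is Theorem \ref{CK}. The translates of $f$ are
the forms $f(\zeta q)$ with $\zeta\in\mu_{p^\infty}$. Case (T) gives the
following two results, in which the algebraic weight is arbitrary.

\begin{thm}\label{siegelintro}
Let $f=\sum a(T)q^T$ be an overconvergent Siegel modular form of genus
$g\geq 1$ and level $\Gamma_1(Np^m)$ such that $R(\U_p)f$ is classical,
where $R(0)\neq0$. If the $a(T)$ agree with the coefficients of a
classical form of this weight and level for all $T$ in one residue class
modulo some power of $p$, then $f$ is classical.
\end{thm}

\begin{thm}\label{sphintro}
On any Shimura variety, let $f$ be an overconvergent form whose level at
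$p$ is a special parahoric subgroup, for instance a hyperspecial one. Let
$\mathfrak a$ be an ideal of finite codimension in the Hecke algebra at
$p$ of that level. If $\mathfrak a f$ consists of classical forms, then
$f$ is classical.
\end{thm}

Already in genus one, Theorem \ref{siegelintro} asks for a single class,
of arbitrarily small density, where \cite{BT} uses all the classes prime
to $p$. For eigenforms on the modular curve, Theorem \ref{sphintro} is
essentially the result of \cite{BT}.

Two limitations should be stated. First, (S) is the bound produced by
Kassaei's method. In higher dimension it is weaker than the bounds of
\cite{TX,BP}; what is new here is (T), and the freedom to choose between
(S) and (T) at each divisor. Second, when $G^{\rm ad}_{\Qp}$ is simple one
may hope that Theorem \ref{sphintro} holds for every ideal which is
non-zero after fixing the central character. We do not prove this in
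rank greater than one.

Here is the idea in the simplest case. Let $f=\sum a_nq^n$ be an elliptic
$\U_p$-eigenform with non-zero eigenvalue, and suppose that $a_n=0$ for
$n\equiv1 \pmod p$. Then
\begin{equation}\label{toy}
f(q)=-\sum_{\zeta^p=1,\ \zeta\neq1}\zeta^{-1}f(\zeta q).
\end{equation}
The Hodge--Tate period map lets us view $f$ as a germ at
$\infty\in\PP^1$. Buzzard's continuation extends it to $\PP^1-\Z_p$. The
substitution $q\mapsto\zeta q$ is a translation by some
$u\in p^{-1}\Z_p$, so $f(\zeta q)$ extends to $\PP^1-(u+\Z_p)$. Hence the
right side of (\ref{toy}) is analytic over $\Z_p$, which is the region
missing on the left.

Two things remain to be done. Equation (\ref{toy}) is known only near
$\infty$, and to glue we must know it on the whole overlap, whose preimage
in the modular tower may have many components. We prove an identity
theorem which settles this for all Shimura varieties, with no study of
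their special fibres. In higher dimension, moreover, $\Z_p$ is replaced by
a compact family of divisors, and different translates of this family meet
in codimension two. The extension lemma removes these intersections.

Both results are proved in \S\ref{lemmas}. In \S\ref{review} we set up
overconvergent forms and their analytic continuation, following Boxer and
Pilloni \cite{BP} in reading the dynamics of $\U$ on the flag variety. The
theorems above are proved in \S\ref{classicality}.

\section{The Extension Lemma}\label{lemmas}

Analytic spaces are Berkovich spaces over $\Cp$, and affinoids are strict.
Let $L\subset\Cp$ be a finite extension of $\Qp$. Let ${\rm Fl}$ be a flag
variety, of dimension $d\geq1$, of a split reductive group over $L$, and
let $\cL$ be an ample line bundle on it. Write $\Fl$ for its
analytification over $\Cp$.

\begin{defn}
The {\it codimension} of a point of $\Fl$ is that of its image in the
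$L$-scheme ${\rm Fl}$. A point of codimension $0$ is {\it generic}. An
open subset of $\Fl$ is {\it large} if it contains every generic point.
\end{defn}

Since $\Cp$ has infinite transcendence degree over $L$, every non-empty
open set contains a generic $\Cp$-point.

Let $(X_i)$ be a cofiltered system of normal projective varieties over
$\overline{\Q}_p$, of pure dimension $d$, with finite surjective
transition maps. Suppose that it carries a line bundle $\omega$ and a
vector bundle $\cV$, compatible with pullback. We use the same letters for
the analytifications. The space $\cX=\varprojlim X_i$ is compact. For
$\xi=(x_i)\in\cX$, let $\cH(\xi)$ be the completed union of the residue
fields $\cH(x_i)$. We make two assumptions.
\begin{itemize}
\item[(H1)] There are birational morphisms $\phi\colon X_i\to X_i^*$ onto
normal projective varieties such that $\omega$ is the pullback of an ample
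line bundle and $\phi_*\cV$ is reflexive.
\item[(H2)] We are given a continuous map $\pi\colon\cX\to\Fl$, isometric
$\Cp$-embeddings $\cH(\pi\xi)\subset\cH(\xi)$, and isomorphisms
$\cL\otimes\cH(\xi)\cong\omega\otimes\cH(\xi)$. For
$s\in H^0(\Fl,\cL^e)$, $\xi\in\cX$ and $\epsilon>0$, there is a local
analytic section of $\omega^e$ on some $X_i$ which differs from $\pi^*s$
by less than $\epsilon$ near $\xi$, in a given local trivialization.
\end{itemize}
Let $\cS$ be the direct image under $\pi$ of the direct limit of the
inverse images to $\cX$ of the sheaves $\cV$. Thus a section of $\cS$ on
$\cU$ is a section on $\pi^{-1}\cU$ which is locally of finite level. Over
a compact subset of $\cU$ it comes from a single $X_i$. In particular
$\cS(\Fl)=\varinjlim H^0(X_i,\cV)$.

We first replace $\pi$ by algebraic maps. For Shimura varieties of Hodge
type this is what Scholze's substitutes for the Hasse invariant achieve
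\cite{Sc}. Our proof uses a theorem of Witaszek in place of perfectoid
spaces.

\begin{lemma}\label{approx}
Let $s_0,\dots,s_n\in H^0(\Fl,\cL^e)$, $e\geq1$, have no common zero. For
all large $i$ there is a finite morphism
$\sigma=(\sigma_0:\dots:\sigma_n)\colon X_i^*\to\PP^n$ such that, for all
$\xi\in\cX$ and all $j$,
\[
|\sigma_j(\xi)|=\max_l|\sigma_l(\xi)|\iff
|s_j(\pi\xi)|=\max_l|s_l(\pi\xi)|.
\]
\end{lemma}

\begin{proof}
By (H2) and compactness, some $X_i$ has a finite cover by affinoids $V_a$,
carrying sections $\tau_{a,j}$ of $\omega^e$, with
\begin{equation}\label{close}
|\tau_{a,j}-\pi^*s_j|<\max_l|\pi^*s_l|
\end{equation}
above $V_a$. We may take all these data to be defined over a finite
extension $L'$ of $\Qp$. After subdividing, we may assume that one section
$\tau_a$ among the $\tau_{a,j}$ is largest throughout $V_a$. Then
$|\tau_a|=\max_l|\pi^*s_l|$, and so $|\tau_a/\tau_b|=1$ on $V_a\cap V_b$.

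By Raynaud's theory \cite{BL}, a projective model of $X_i$ has an
admissible blow-up $\fX$ on which the $V_a$ come from an open cover, and
on which the functions $\tau_{a,j}/\tau_a$ and $\tau_a/\tau_b$ are
regular. The scheme $\fX$ is flat and projective over $\cO_{L'}$. The
$\tau_a$ generate a formal line bundle, which algebraizes to a model $\fL$
of $\omega^e$. By (\ref{close}), the $\tau_{a,j}$ glue on the reduced
special fibre $Z$ to sections $\bar\tau_j$ which generate $\fL|_Z$. High
$p$-power powers of them extend to the special fibre itself, so $\fL$ is
semiample there. It is semiample on the generic fibre by (H1).

By \cite[Theorem 1.2]{Wi}, a line bundle on a proper $\cO_{L'}$-scheme is
semiample if it is so on both fibres. Hence there is a morphism
$\psi\colon\fX\to\fY$ onto a flat projective $\cO_{L'}$-scheme, with
$\psi_*\cO_\fX=\cO_\fY$, such that a power of $\fL$ is the pullback of an
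ample bundle. The fibres of $\psi$ are geometrically connected, so
${\rm Spec}(\psi_*\cO_Z)$ maps to the special fibre of $\fY$ by a finite
universal homeomorphism. In characteristic $p$, high $p$-power powers of
sections descend along such a map \cite[Lemma 1.4]{Ke}. By Serre
vanishing, sufficiently high ones lift to $\fY$. We obtain $r\geq1$ and
$\sigma_j\in H^0(\fX,\fL^r)$ with $\sigma_j|_Z=\bar\tau_j^{\,r}$.

These sections have no common zero, and the stated equivalence follows
from (\ref{close}). On $X_i^*$, and likewise at any higher level, they are
sections of an ample bundle. So they define a finite morphism.
\end{proof}

\begin{lemma}[The Identity Theorem]\label{identity}
Let $\cU$ be large. If $h\in\cS(\cU)$ vanishes on a non-empty open subset
of $\cU$, then $h=0$.
\end{lemma}

\begin{proof}
Let $Y\subset\pi^{-1}\cU$ be the set where the germ of $h$ is non-zero. It
is open and closed, because the $X_i$ are normal and the transition maps
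are open. Suppose that $Y\neq\emptyset$. Then $\pi(Y)$ contains a
$\Cp$-point $y$. Choose a generic $\Cp$-point $x$ near which $h$ vanishes.

{\it Step 1: a compact domain containing $x$ and $y$.} Take a translate
$\mathbb A^d$ of the open Bruhat cell which contains both points, and
coordinates in which $x=0$ and $y=(1,0,\dots,0)$. Let $\ell$ be the
$z_1$-axis. A point of $\ell$ which is not a $\Cp$-point has $x$ in its
Zariski closure, so it is generic and lies in $\cU$. Therefore
\[
E=\{0\}\cup\{1/z: z\in\ell-\cU\}
\]
is a compact subset of $\Cp$, and $1\notin E$. Every continuous function
$E\to\Cp$ is a uniform limit of polynomials \cite{Kap}. Taking a
polynomial $Q$ close to $1/(w-1)$ on $E$, we find that
$\gamma(w)=w(1-(w-1)Q(w))$ satisfies
\[
\gamma(0)=0,\qquad\gamma(1)=1,\qquad|\gamma|<1\ \text{on } E.
\]
The rational function $\nu_1=1/\gamma(1/z_1)$ vanishes only at $z_1=0$,
and $\{|\nu_1|\leq1\}$ is a compact subset of $\ell\cap\cU$ containing
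$y$. Put $\nu_j=z_j/\epsilon$ for $j\geq2$, with $\epsilon\in\Cp^\times$,
and $\|\nu\|=\max_j|\nu_j|$. Let $O\subset\mathbb A^d$ be the complement
of the poles of $\nu_1$. For small $\epsilon$ the compact set
$\cK=\{z\in O:\|\nu(z)\|\leq1\}$ lies in $\cU$. It contains $y$, and $x$
is the only zero of $\nu$.

{\it Step 2: normalization.} Let $r$ be the minimum of $\|\nu\circ\pi\|$
on the compact set $Y\cap\pi^{-1}\cK$. It is positive since
$x\notin\pi(Y)$. We claim that $r\in|\Cp^\times|$, and for this we may
assume $r<1$. Let $\xi=(x_i)$ attain the minimum. By (H2), some $x_i$ has
an affinoid neighbourhood whose preimage lies in $Y\cap\pi^{-1}\cK$, and
on which $\|\nu\circ\pi\|$ is the maximum of the absolute values of $d$
analytic functions. A positive minimum of such a function on an affinoid
lies in $|\Cp^\times|$, by the maximum principle. This proves the claim.
After rescaling $\nu$, which shrinks $\cK$, we have
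\begin{equation}\label{one}
Y\cap\pi^{-1}\cK\neq\emptyset,\qquad
\|\nu\circ\pi\|=1\ \text{ on }\ Y\cap\pi^{-1}\cK.
\end{equation}

{\it Step 3: a contradiction.} The open Bruhat cell is the non-vanishing
locus of a section of $\cL$. So there is a section $s_0$ of a very ample
power $\cL^e$, with non-vanishing locus $O$, such that the $s_j=\nu_js_0$
for $1\leq j\leq d$ are global sections. Let $s_{d+1},\dots,s_n$ be a
basis of $H^0(\Fl,\cL^e)$, scaled so that $|s_j|<|s_0|$ on $\cK$. Then
$\cK=\{|s_0|=\max_j|s_j|\}$.

Apply Lemma \ref{approx}, with $i$ so large that $h$ comes from $X_i$ over
$\cK$. The affinoid $\cK^*=\{|\sigma_0|=\max_j|\sigma_j|\}\subset X_i^*$
has preimage $\pi^{-1}\cK$, and is finite over the unit polydisc
$\mathbb B^n$. On it we have $|\sigma_j/\sigma_0|<1$ for $j>d$. A map of
affinoids is finite if and only if its reduction is finite
\cite[6.3.5]{BGR}, and hence
\[
(\sigma_1/\sigma_0,\dots,\sigma_d/\sigma_0)\colon\cK^*\to\mathbb B^d
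\]
is finite. Since $\phi$ is proper with connected fibres,
$Y\cap\pi^{-1}\cK$ is the preimage of a non-empty open and closed subset
of $\cK^*$. This subset has dimension $d$, so it maps onto $\mathbb B^d$.
At a point above the origin, Lemma \ref{approx} gives $|s_j|<|s_0|$ for
$1\leq j\leq d$. This contradicts (\ref{one}).
\end{proof}

\begin{lemma}[The Extension Lemma]\label{extension}
Let $\cU\subset\Fl$ be an open set containing every point of codimension
at most one. Then every $h\in\cS(\cU)$ is the restriction of a global
section of $\cV$ on some $X_i$.
\end{lemma}

\begin{proof}
Let $\cL^e$ be very ample. Choose sections $s_2,\dots,s_d$ whose
coefficients in an $L$-rational basis are algebraically independent over
$L$. Their common zeros form a curve which misses every closed
$L$-subvariety of codimension at least two. This curve therefore lies in
$\cU$. Choose $s_0,s_1$ with no common zero on it. After multiplying
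$s_0,s_1$ by a small constant, the compact neighbourhood
\[
\cK=\{\max(|s_0|,|s_1|)=\max_j|s_j|\}
\]
of the curve lies in $\cU$.

Let $\sigma\colon X_i^*\to\PP^d$ be given by Lemma \ref{approx}, with $i$
so large that $h$ comes from $X_i$ over $\cK$. By relative GAGA, $h$ gives
a section of $\cG=\sigma_*\phi_*\cV$ on
\[
\cK_0=\{\max(|x_0|,|x_1|)=\max_j|x_j|\}\subset\PP^d.
\]
The sheaf $\cG$ is reflexive, by (H1) and since $\sigma$ is finite and
dominant on each component. Dualizing a presentation of $\cG^\vee$ gives
an exact sequence
\[
0\to\cG\to\bigoplus\cO(a_l)\to\bigoplus\cO(b_l).
\]
Now $\cK_0$ is a union of two polydiscs, and comparing monomials shows
that
\[
H^0(\cK_0,\cO(a))=x_0^a\,\Cp\langle x_j/x_0\rangle\cap
x_1^a\,\Cp\langle x_j/x_1\rangle=H^0(\PP^d,\cO(a)).
\]
Hence $H^0(\cK_0,\cG)=H^0(\PP^d,\cG)=H^0(X_i,\cV)$. We get a global
section which agrees with $h$ on the interior of $\cK$, and so on $\cU$ by
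Lemma \ref{identity}.
\end{proof}

The last step is a form of the rigid Koecher principle; compare
\cite[Lemma 7.2]{KST}. For case (S) we also need a variant of Kassaei's
gluing lemma \cite{Kas1}, with the same proof.

\begin{lemma}\label{gluing}
Let $Y$ be a smooth analytic space with a vector bundle $\cV$, equipped
with a continuous norm. Suppose given $F(x)\in\cV\otimes\cH(x)$ for all
$x\in Y$. Assume that for every $\epsilon>0$, each point has a
neighbourhood on which $F$ is within $\epsilon$ of an analytic section.
Then $F$ is analytic.
\end{lemma}

\begin{proof}
We may assume that $Y$ is a smooth affinoid and $\cV=\cO$. Let $\check\cO$
be the sheaf of functions of absolute value less than $1$. By
\cite[Theorem 2]{Ba}, some $c\in\Cp^\times$ with $|c|\leq1$ kills
$H^1(Y,\check\cO)$. Given $\epsilon\in\Cp^\times$, choose a finite
affinoid cover and analytic functions $F_a$ on its members with
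$|F_a-F|<|\epsilon|$. Then $c(F_a-F_b)/\epsilon=h_a-h_b$ for some sections
$h_a$ of $\check\cO$. The $F_a-\epsilon h_a/c$ glue to an analytic
function within $|\epsilon/c|$ of $F$. Now let $\epsilon\to0$.
\end{proof}

\section{Overconvergent automorphic forms}\label{review}

\subsection{Shimura varieties and automorphic forms}
Let $(G,X)$ be a Shimura datum of dimension $d\geq1$. Fix an embedding
$\overline\Q\subset\overline\Q_p$ and a neat level away from $p$. (Other
tame levels are treated by taking invariants.) A {\it weight} is an
irreducible algebraic representation of the Levi group $M_\mu^c$, as in
\cite[\S1.1]{BP}. It determines an automorphic vector bundle, with
canonical extension $\cV$ to the toroidal compactifications, and a
$G$-equivariant vector bundle $\cW$ on the Hodge--Tate flag variety
${\rm Fl}$. We take for $L$ a field which splits $G$.

For a compact open $J\subset G(\Qp)$, choose a smooth projective toroidal
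compactification $X_J$ of level $J$. Its normalizations in the Shimura
varieties of smaller level at $p$ form a tower $(X_i)$. Let $\omega$ be
the sheaf of logarithmic $d$-forms. We check the assumptions of
\S\ref{lemmas}.

For (H1), let $X_i^*$ be the Baily--Borel compactification. Then $\omega$
is the pullback of an ample bundle \cite[Proposition 3.4]{Mu}. Suppose
that $G^{\rm ad}$ is $\Q$-simple. Then either $d=1$ and $\phi$ is an
isomorphism, or the boundary of $X_i^*$ has codimension at least two. In
the second case Koecher's principle (see \cite[\S4.2]{La}), applied to all
the $\cV\otimes\omega^n$, identifies $\phi_*\cV$ with the direct image of
$\cV$ from the open Shimura variety. In both cases $\phi_*\cV$ is
reflexive. In general, each component has a finite cover which is a
product of such varieties, on which $\cV$ is a sum of external tensor
products. Reflexivity is preserved by external products, finite dominant
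direct images and direct summands, and (H1) follows.

For (H2), let $\pi$ be the Hodge--Tate period map. It was introduced in
\cite{Sc}. For the toroidal tower of a general Shimura variety it is
deduced from \cite{DLLZ} in \cite[\S4.4]{BP} and \cite[\S4]{RC}. It is a
map of ringed sites for the completed structure sheaf $\widehat\cO$ of the
tower, it is compatible with the action of $G(\Qp)$, and there are
equivariant isomorphisms
\begin{equation}\label{HT}
\pi^*\cW\cong\cV\otimes\widehat\cO,
\end{equation}
Tate twists being trivialized over $\Cp$. The bundle $\omega$ corresponds
to the anticanonical bundle $\cL$ of ${\rm Fl}$
\cite[Theorem 1.1.4]{RC}, which is ample. The value at $\xi$ of a section
of $\widehat\cO$ is a Galois invariant element of a completed algebraic
closure of $\cH(\xi)$, so it lies in $\cH(\xi)$ by the Ax--Sen--Tate
theorem. It is therefore within $\epsilon$ of the value of an analytic
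function of finite level, and this inequality persists near $\xi$ by
continuity. This gives (H2).

A refinement of the cone decomposition induces proper birational maps of
normal varieties, compatible with $\pi$ and $\cV$. So $\cS$ is independent
of our choices, and is a $G(\Qp)$-equivariant sheaf on $\Fl$. For a
$J$-stable open set $W$, the space $\cS(W)^J$ consists of the sections of
$\cV$ on the image of $\pi^{-1}W$ in $X_J$. The {\it classical forms} are
the elements of $\cS(\Fl)$. Those of level $J$ form the finite dimensional
space $\cM(J)=H^0(X_J,\cV)$.

Fix a continuous $J$-invariant norm on $\cW$, and transport it to $\cV$ by
(\ref{HT}). For $g\in G(\Qp)$ and $y\in\Fl$, let $\|g\|_y$ be the norm of
$g\colon\cW_{g^{-1}y}\to\cW_y$. If $h\in\cS(W)$ has supremum $|h|_W$, and
$\pi\xi\in gW$, then
\begin{equation}\label{norm}
|(gh)(\xi)|\leq\|g\|_{\pi\xi}\,|h|_W.
\end{equation}

\subsection{Overconvergent forms}
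Fix a cocharacter $\lambda$ of $G_{\Qp}$ defined over $\Qp$, and put
$t=\lambda(p)$. Let $\bM$ be the centralizer of $\lambda$. Let
$\bP=\bM\bN$ and $\bar\bP=\bM\bar\bN$ be the associated parabolic
subgroups, where conjugation by $t$ contracts $\bN$. We use the same
letters for their groups of $\Qp$-points.

We recall the Bruhat decomposition in dynamical terms. Each orbit of the
algebraic group $\bar\bP$ on $\Fl$ contains exactly one component of the
fixed locus of $\lambda$. It consists of the points $y$ such that
$t^{-n}y$ tends to that component, and the convergence is uniform on
compact sets. Let $\cB$ be the open orbit, and $\cZ$ its fixed component.
Then $\cZ$ is stable under $\bP$.

We call $J$ {\it adapted} if $J=\bN_J\bM_J\bar\bN_J$, where the subscript
denotes intersection with $J$, and if $t\bN_Jt^{-1}\subset\bN_J$ and
$t^{-1}\bar\bN_Jt\subset\bar\bN_J$. In this case, as $g$ and $\gamma$ run
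through representatives of $Jt^nJ/J$ and $JtJ/J$, the product $g\gamma$
runs through representatives of $Jt^{n+1}J/J$.

\begin{defn}\label{oc}
The space of {\it overconvergent forms} of level $J$ is
\[
\cM^\dagger(J)=\varinjlim_W\cS(W)^J,
\]
where $W$ runs through the $J$-stable open neighbourhoods of $\cZ$.
\end{defn}

By Lemma \ref{identity}, $\cM(J)$ injects into $\cM^\dagger(J)$. Let $J$
be adapted. Then $J\cZ=\bar\bN_J\cZ$ is a compact subset of $\cB$ which
$t^{-1}$ maps into itself. So for each $W_1$ as in the definition there is
another, $W_0$, with $t^{-n}W_0\subset W_1$ for all $n\geq0$. The set
$W=\bigcup_nJt^{-n}W_0$ lies in $W_1$ and satisfies $t^{-1}W\subset W$.
Such $W$ are thus cofinal, and
\[
\U=\sum_{\gamma\in JtJ/J}\gamma
\]
acts on $\cS(W)^J$ and on $\cM^\dagger(J)$. We say that $f$ has {\it finite
slope} if $R(\U)f\in\cM(J)$ for some $R\in\Cp[x]$ with $R(0)\neq0$. With
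this convention every classical form has finite slope.

\subsection{Analytic continuation}
Let $J$ be adapted, and put
\[
\Omega_J=\{y\in\Fl: Jy\subset\cB\}=\bigcap_{u\in\bN_J}u\cB.
\]
This set is open because $J$ is compact. It is large, and it contains
$\cZ$. The following is Buzzard's argument \cite{Bu}.

\begin{prop}\label{buzzard}
A form $f\in\cM^\dagger(J)$ of finite slope extends to an element of
$\cS(\Omega_J)^J$.
\end{prop}

\begin{proof}
Let $R(\U)f$ be classical, with $R(0)\neq0$. Then $\Cp[\U]f$ is finite
dimensional. Let $E$ be the sum of its generalized eigenspaces for the
roots of $R$. The components of $f$ in the other generalized eigenspaces
lie in $\Cp[\U]R(\U)f$, so they are classical. We may therefore assume
$f\in E$.

Choose a $J$-stable neighbourhood $W$ of $\cZ$, with $t^{-1}W\subset W$,
so small that $E$ lifts $\U$-equivariantly to bounded elements of
$\cS(W)^J$. Since $\U$ is invertible on $E$, we can put $f_n=\U^{-n}f$.
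Then
\begin{equation}\label{recursion}
f_n=\sum_{\gamma\in JtJ/J}\gamma f_{n+1}\quad\text{on }W.
\end{equation}
The sum $\sum_{g\in Jt^nJ/J}gf_n$ is a $J$-invariant section on
$W_n=\bigcap_{g\in Jt^nJ}gW$. The $W_n$ increase, and these sections are
compatible by (\ref{recursion}). If $y\in\Omega_J$, then $Jy$ is a compact
subset of $\cB$. So $t^{-n}Jy\subset W$, that is $y\in W_n$, for large
$n$.
\end{proof}

\subsection{Schubert divisors and an estimate}
By a {\it Schubert divisor} we mean the closure $D$ of a $\bar\bP$-orbit
$D^\circ$ of codimension one. These are the divisorial components of the
complement of $\cB$. They are defined over $L$, and $\cB\cup D^\circ$ is
open. Distinct Schubert divisors have distinct classes in the Picard
group, on which $G$ acts trivially. Hence, for $g\in G(\Qp)$,
\begin{equation}\label{pic}
gD\cap\cB=\emptyset\ \Longrightarrow\ gD=D.
\end{equation}

\begin{defn}
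Let $\bN_D$ be the stabilizer of $D$ in $\bN$. Let $\cZ_D$ be the fixed
component in $D^\circ$. We denote by $c_D$ the least valuation of an
eigenvalue of $t$ on the fibre of $\cW$ at a point of $\cZ_D$. It does not
depend on the point, as $\cZ_D$ is connected.
\end{defn}

\begin{lemma}\label{estimate}
Let $\cK\subset\cB\cup D^\circ$ be compact, and let $W$ be a neighbourhood
of $\cZ$. There is a constant $A$ such that $\|t^n\|_y\leq Ap^{-nc_D}$
whenever $n\geq0$, $y\in\cK$ and $t^{-n}y\notin W$.
\end{lemma}

\begin{proof}
We may assume that $W$ is open and $t^{-1}W\subset W$. Choose a maximal
torus containing $\lambda$. The Weyl translates of the open Bruhat cell
cover $\Fl$. On each of these charts, $t$ acts diagonally in suitable
coordinates, and acts by a constant diagonal matrix in a suitable
trivialization of $\cW$.

Consider the charts which meet $\cZ_D$. Group their coordinates as
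$(z^-,z^0,z^+)$, according as $t^{-1}$ contracts, fixes or expands them.
Then $\cZ_D$ is given by $z^\pm=0$, and $D$ by $z^+=0$. In each such chart
take the box
\[
Q=\{|z^0|\leq r,\ |z^\pm|\leq\epsilon\}.
\]
Here $r$ is so large that the interiors of the boxes cover $\cZ_D$, and
$\epsilon$ is so small that $Q\subset\cB\cup D^\circ$. The set
$Q'=t^{-1}Q\cap\{|z^+|\geq\epsilon\}$ is a compact subset of $\cB$, and
$t^{-1}Q\subset Q\cup Q'$.

For $y\in\cK$, the sequence $t^{-j}y$ enters $W$ or the interior of a box.
By compactness it does so within a bounded number of steps. It can leave a
box $Q$ only through $Q'$, and from there it reaches $W$ within a bounded
number of steps. Thus if $t^{-n}y\notin W$, all but a bounded number of
the first $n$ steps take place consecutively in one box. Each of these
contributes a factor at most $p^{-c_D}$ for the norm given by the
trivialization, and on $Q$ that norm is equivalent to the fixed one.
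\end{proof}

\section{Classicality of overconvergent forms}\label{classicality}

We keep the Shimura datum, the prime, the weight and the cocharacter
$\lambda$ arbitrary. The precise form of Theorem \ref{mainintro} is as
follows.

\begin{thm}\label{main}
Let $J$ be adapted and $f\in\cM^\dagger(J)$. Suppose that
$R(\U)f\in\cM(J)$, where $R\in\Cp[x]$ and $R(0)\neq0$. Assume that every
Schubert divisor $D$ satisfies one of the following conditions.
\begin{itemize}
\item[(S)] The roots of $R$ have valuation less than $c_D$.
\item[(T)] In a neighbourhood of $\cZ$ we have
$f=F+\sum_{j=1}^lu_jf_j$, where $F$ is classical of some level, $f_j$ is
overconvergent of finite slope and adapted level $J_j$, and
$u_j\in\bN-\bN_D\bN_{J_j}$.
\end{itemize}
Then $f\in\cM(J)$.
\end{thm}

We first draw the consequences. Let $G={\rm GSp}_{2g}$, let the level be
$\Gamma_1(Np^m)$, and let the weight be $k_1\geq\dots\geq k_g$. Take
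$\lambda$ so that $\bP$ is the Siegel parabolic and
$\U f(A)=\sum_H{\rm pr}^*f(A/H)$, the sum being over the Lagrangian
subgroups $H\subset A[p]$ which meet the level structure trivially. Then
$\cZ$ is a rational point of the Lagrangian Grassmannian. Above $J\cZ$
lies the ordinary component on which the level structure generates the
canonical subgroup \cite{Sc}, so Definition \ref{oc} is the usual one. We
have $\U=p^{g(g+1)/2}\U_p$, where $\U_p$ replaces $a(T)$ by $a(pT)$. The
element $t^{-1}$ acts as the operator $\V\colon q^T\mapsto q^{pT}$.

There is one Schubert divisor. Its stabilizer is $\bar\bP$, so $\bN_D=1$.
On the fibre of the Hodge bundle at a point of $\cZ_D$, the eigenvalues of
$t$ are $1,\dots,1,p$, and hence $c_D=k_g$. For $g=1$, case (S) of the
theorem is therefore Theorem \ref{CK}.

\begin{cor}\label{siegel}
Let $f$ be an overconvergent Siegel modular form as above.
\begin{itemize}
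\item[(a)] If $f$ has finite slope, and its coefficients agree with those
of some $F\in\cM(J)$ for all $T\equiv T_0\pmod{p^n}$, then $f$ is
classical.
\item[(b)] If
$(b_{-r}\V^r+\dots+b_{-1}\V+b_0+b_1\U_p+\dots+b_s\U_p^s)f$ is classical of
level $\Gamma_1(Np^{m+r})$, with $r\geq1$ and $b_{-r}\neq0$, then so is
$f$.
\end{itemize}
\end{cor}

\begin{proof}
(a) Congruences are taken in the lattice of half-integral symmetric
matrices. We have $\bN={\rm Sym}_g(\Qp)$ and $\bN_J={\rm Sym}_g(\Z_p)$.
For $B\in{\rm Sym}_g(\Z_p)$, let $u_B\in\bN$ correspond to $p^{-n}B$. On
each connected component of the tower, $u_B$ multiplies the coefficient of
$q^T$ at the standard cusp by $\zeta^{{\rm tr}(TB)}$, where $\zeta$ is a
primitive $p^n$-th root of unity depending on the component. We regard
$\zeta$ as a locally constant function on the tower. It is fixed by $\bN$
and by $t$.

Put $h=f-F$. By orthogonality of characters,
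$\sum_{B\bmod p^n}\zeta^{-{\rm tr}(T_0B)}u_Bh$ has zero expansion at all
these cusps. They meet every connected component of $\pi^{-1}\cZ$, by the
irreducibility of the Igusa tower \cite[V.7]{FC}. Hence, near $\cZ$,
\[
h=-\sum_{B\not\equiv0}u_B\big(\zeta^{-{\rm tr}(T_0B)}h\big).
\]
The forms in brackets have finite slope for the adapted subgroup
$J'\subset J$ on which the similitude is $1$ modulo $p^n$. Since
$\bN_{J'}=\bN_J$ and $u_B\notin\bN_J$, condition (T) holds.

(b) Since $\U_p\V=1$, the hypothesis says that $R(\U_p)\V^rf$ is
classical, where $R(x)=\sum_ib_ix^{i+r}$ and $R(0)\neq0$. The coefficients
of $\V^rf$ vanish on every non-zero class modulo $p$. By (a), $\V^rf$ is
classical, and hence so is $f=\U_p^r\V^rf$.
\end{proof}

\begin{rem}
Part (a) is Theorem \ref{siegelintro}, and its hypotheses are needed. Let
$h$ be a non-classical elliptic eigenform of finite slope. Then
$h-\V\U_ph$ is killed by $\U_p$ and has no coefficients in the zero class
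modulo $p$, but it is not classical, by (a) applied to $h$. So we cannot
allow $R(0)=0$. The form $h(q^\ell)$, for a prime $\ell\neq p$, shows that
we cannot use a class modulo $\ell$.
\end{rem}

We return to a general $G$. Take $\lambda$ so that $\bP$ is a minimal
parabolic subgroup over $\Qp$. Let $K$ be the parahoric subgroup of a
special vertex in the apartment of the maximal split torus of $\bM$. The
Iwasawa decomposition gives $K\cZ=G(\Qp)\cZ$. So $\cM^\dagger(K)$ is the
space of $K$-invariants in the smooth representation $\Pi$ of $G(\Qp)$ on
germs of sections of $\cS$ along $K\cZ$. In particular, the Hecke algebra
$\mathbb T=\Cp[K\backslash G(\Qp)/K]$ acts on it. In the Siegel case with
$K={\rm GSp}_{2g}(\Z_p)$, this is the usual space of overconvergent forms
of level prime to $p$. We now prove Theorem \ref{sphintro}.

\begin{cor}\label{spherical}
Let $f\in\cM^\dagger(K)$, and let $\mathfrak a\subset\mathbb T$ be an
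ideal of finite codimension. If $\mathfrak af\subset\cM(K)$, then
$f\in\cM(K)$.
\end{cor}

\begin{proof}
The space $\mathbb Tf$ is finite dimensional. Let $I\subset K$ be the
Iwahori subgroup containing $K\cap\bar\bP$; it is adapted. The Hecke
algebra of level $I$ is a finite module over the Bernstein centre
\cite{Be}, which maps $f$ into $\mathbb Tf$. So $f$ generates a finite
dimensional submodule of $\Pi^I$. The element $\U=[ItI]$ is invertible, by
the Iwahori--Matsumoto relations \cite{Vi}. Hence the image of $f$ in
$\cM^\dagger(I)$ has finite slope.

Let $D$ be a Schubert divisor. Its stabilizer in $G(\Qp)$ contains
$\bar\bP$, so it is a parabolic subgroup. It is a proper one, because
$G(\Qp)$ is Zariski dense in $G$. Choose a simple relative root $a$ which
is not a root of its Levi subgroup, and let $\bN^a\subset\bN$ be the root
group. The projection $\bN\to\bN^a$ is a homomorphism which kills $\bN_D$
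and maps $\bN_I$ onto $I\cap\bN^a$. As the vertex is special, there is
$u\in K\cap\bN^a$ with $u\notin I$. Then $u\notin\bN_D\bN_I$, and the
identity $f=uf$ is a relation of type (T).

By Theorem \ref{main}, $f$ agrees near $\cZ$ with some $F\in\cM(I)$. By
Lemma \ref{identity}, $F$ is also fixed by $K\cap\bN$. This group and $I$
generate $K$, so $F\in\cM(K)$, and $f=F$ near $K\cZ$.
\end{proof}

\subsection{Proof of the Theorem}
We will extend $f$ over all points of codimension one. We begin with the
divisors of type (S), for which we sum Kassaei's series \cite{Kas1} on the
flag variety. Put
\[
\Omega_D=\{y\in\Fl: Jy\subset\cB\cup D^\circ\}.
\]
This is a $J$-stable open set containing $\Omega_J$.

\begin{prop}\label{series}
If $D$ satisfies {\rm (S)}, then $f$ extends to $\Omega_D$.
\end{prop}

\begin{proof}
We keep the reduction and the notation of the proof of Proposition
\ref{buzzard}. Choose $\beta<c_D$ greater than the valuations of the roots
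of $R$. Then $|f_n|_W=O(p^{n\beta})$. Fix a $J$-stable compact set
$\cK\subset\Omega_D$, and a $J$-stable open neighbourhood $W'$ of $\cZ$
whose closure lies in $W$.

Let $y=\pi\xi\in\cK$, $g\in Jt^nJ$ and $\gamma\in JtJ$. By Lemma
\ref{estimate} and (\ref{norm}), there is a constant $A$ such that, with
$\delta_n=Ap^{-n(c_D-\beta)}$,
\begin{align}
|(gf_n)(\xi)|&\leq\delta_n
&&\text{if }g^{-1}y\in W-W',\label{small1}\\
|(g\gamma f_{n+1})(\xi)|&\leq\delta_n
&&\text{if }g^{-1}y\notin W\text{ and }(g\gamma)^{-1}y\in W.\label{small2}
\end{align}
Define, point by point,
\[
\Sigma_n(y)=\{g\in Jt^nJ/J: g^{-1}y\in W\},\qquad
F_n(\xi)=\sum_{g\in\Sigma_n(y)}(gf_n)(\xi).
\]
If $g\in\Sigma_n(y)$, then every $g\gamma$ lies in $\Sigma_{n+1}(y)$, and
by (\ref{recursion}) the corresponding terms of $F_{n+1}(\xi)$ add up to
$(gf_n)(\xi)$. The other terms of $F_{n+1}(\xi)$ satisfy (\ref{small2}).
So $|F_{n+1}-F_n|\leq\delta_n$ above $\cK$. As $\cK$ is arbitrary, the
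$F_n$ converge above $\Omega_D$ to a $J$-invariant limit $F_\infty$, and
$|F_\infty-F_n|\leq\delta_n$ above $\cK$. If $y\in\Omega_J$, then
$\Sigma_n(y)=Jt^nJ/J$ for large $n$. So $F_\infty=f$ above $\Omega_J$.

It remains to prove that $F_\infty$ is analytic. Fix $n$ and an interior
point $y$ of $\cK$. Put $\Sigma=\Sigma_n(y)$ and
$h=\sum_{g\in\Sigma}gf_n$, which is a section of $\cS$ near $y$. For $y'$
near $y$ we have $\Sigma\subset\Sigma_n(y')$, and $g^{-1}y'\notin W'$ for
all $g\notin\Sigma$. By (\ref{small1}), $|F_\infty-h|\leq\delta_n$ above a
neighbourhood of $y$.

The stabilizer $J_\Sigma$ of $\Sigma$ in $J$ is open, fixes $h$, and
contains the stabilizer of $y$. So the compact sets $jJ_\Sigma y$, for
$j\in J/J_\Sigma$, are disjoint. Taking $jh$ near $jJ_\Sigma y$, we get a
$J$-invariant section near $Jy$ which is within $\delta_n$ of $F_\infty$.
This section descends to the smooth variety $X_J$. Since $\delta_n\to0$,
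Lemma \ref{gluing} applies on $X_J$ and completes the proof.
\end{proof}

Now let $D$ satisfy (T). By Proposition \ref{buzzard}, the right side of
the relation in (T) extends to
\[
\Omega'_D=\bigcap_ju_j\Omega_{J_j}
=\bigcap_j\ \bigcap_{u\in\bN_{J_j}}u_ju\cB.
\]
Thus the germ of $f$ along $\cZ$ extends to $\Omega'_D$. This germ is
fixed by $\bN_J$, so it also extends to $u\Omega'_D$ for every
$u\in\bN_J$.

Let $\cU$ be the union of $\Omega_J$, of the $\Omega_D$ for $D$ of type
(S), and of the $u\Omega'_D$ for $D$ of type (T) and $u\in\bN_J$. Each of
these sets is large, contains $\cZ$, and carries a section equal to $f$
near $\cZ$. The intersection of any two of them is again large, so the two
sections agree on it by Lemma \ref{identity}. They glue to a section
$\mathbf f\in\cS(\cU)$.

We claim that $\cU$ contains every point $y$ of codimension at most one.
Suppose that $y\notin\Omega_J$. Then $u^{-1}y\notin\cB$ for some
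$u\in\bN_J$. Since $\cU$ is stable under $\bN_J$, we may assume that $y$
lies above the generic point of a Schubert divisor $D$. For $g\in G(\Qp)$,
it follows from (\ref{pic}) that $gy\in D^\circ$ if $gD=D$, and that
$gy\in\cB$ otherwise. In particular $y\in\Omega_D$, which proves the claim
if $D$ has type (S). If $D$ has type (T), then no $u_ju$ with
$u\in\bN_{J_j}$ stabilizes $D$, because $u_j\notin\bN_D\bN_{J_j}$. Hence
$y\in\Omega'_D$, and the claim is proved.

By Lemma \ref{extension}, $\mathbf f$ is the restriction of a classical
form. This form is $J$-invariant on $\Omega_J$, and so everywhere by Lemma
\ref{identity}. Therefore $f\in\cM(J)$, and Theorem \ref{main} is proved.
\qed

\begin{rem}
The sets $\cZ$, $\Omega_J$ and $\Omega_D$ depend on $\lambda$ only through
$\bP$ and $\bM$. The proof therefore allows (S) to be checked, for each
$D$ separately, with another cocharacter defining the same $\bP$ and
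$\bM$, to which $J$ is adapted, and with another polynomial. For Hilbert
modular forms, for example, there is one divisor for each embedding of the
totally real field into $\Cp$. One may use small slope at some of the
primes above $p$, and relations among translates at the others.
\end{rem}

\end{document}
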